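\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title{Planar Wasserstein Spaces Are Not Snowflake Universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Andoni, Naor and Neiman proved that for $p>1$ the $1/p$-snowflake of every finite metric space embeds almost isometrically into the Wasserstein space $\cP_p(\R^3)$. They asked whether bounded distortion can be achieved over the plane. We show that it cannot, for any $p>1$ and any snowflake exponent. The main tool is a Bourgain--Brezis type inequality for families of planar $L^1$-fields whose divergence depends linearly on random signs. It holds for every weight, with a constant independent of the weight. We combine it with a splitting of transport fields into a dominated part and a concentrated part.
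\end{abstract}

\noindent\textbf{\textit{Mathematics Subject Classification:}} 46B85, 49Q22, 42B25

\section{Introduction}

The Wasserstein space $\cP_p(\R^d)$ can be metrically very rich even when $d$ is small. Andoni, Naor and Neiman \cite{ANN} showed that for $p>1$ and $\theta\le 1/p$ the $\theta$-snowflake of every finite metric space embeds into $\cP_p(\R^3)$ with distortion arbitrarily close to one. For $p=2$ this produced a nonnegatively curved Alexandrov space with respect to which there are no expanders.

The mechanism is that for $p>1$ mass can be shifted along a fine chain of atoms at almost no cost. In three dimensions such chains can be wired into any network. In the plane they have to cross, and the construction breaks down. It is left open in \cite{ANN} whether the $1/2$-snowflake of every finite metric space embeds into $\cP_2(\R^2)$ with bounded distortion. The question is posed there alongside Bourgain's universality question for $\cP_1(\R^2)$, \cite{Bo86}.

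Earlier results show that the planar spaces are large as well. The space $\cP_1(\R^2)$ does not embed into $L^1$, see \cite{NaSc} and, for sharp bounds, \cite{GaOs}. By work of Austin and Naor, reported in \cite{ANN}, the same holds for $\cP_2(\R^2)$, and the finite subsets of the $1/2$-snowflake of $\cP_1(\R^2)$ embed into $\cP_2(\R^2)$ with bounded distortion. Moreover, finite cotype, the usual obstruction to universality, does not exclude snowflake universality, \cite{Un}.

Our contribution is a negative answer to the question of \cite{ANN} for all $p>1$ and all $\theta>0$, Theorem \ref{thm:main}. Thus three is the smallest dimension in which snowflake universality occurs.

The scheme of the proof has a parallel in Ginster's work on dislocation energies with mixed growth, \cite{Gi}, which builds on that of Bourgain and Brezis, \cite{BoBr}. There, an underdetermined linear problem is solved by one function which obeys a Hilbert space bound and an $L^q$-bound at the same time. Duality then gives an estimate for $L^1$-fields, and this is applied to fields which split into a regular and a concentrated part. Our proof has three analogous steps, with two differences. The second exponent concerns the target space rather than the space variable. And since chains of atoms distort the geometry of the plane, we must allow an arbitrary weight. This rules out the Fourier analysis of \cite{BoBr,Gi}. We replace it by a multilevel extension operator adapted to the weight.

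Several ideas are borrowed. Estimating random sums in quotients of $L^1$ by lifting them goes back to Pisier and Bourgain, \cite{Pi78,Bo84}. Our extension resembles the operator-dependent interpolation of multigrid methods, \cite{ABDP}. Its analysis uses hole filling, \cite{Wi}, random dyadic grids, \cite{NTV}, and martingale type, \cite{Pi75}. The passage from a linear to a metric inequality is a Gaussian variant of the smoothing and approximation scheme for metric cotype, \cite{MeNa,GMN}.

Notation is fixed in Subsection \ref{sec:setting} and the results are stated in Subsection \ref{sec:results}. Section \ref{sec:BB} contains the weighted inequality. In Section \ref{sec:mixed} we construct potentials and transport fields, and in Section \ref{sec:proof} we deduce the non-embedding result.

\subsection{Setting of the Problem}\label{sec:setting}

Let $1<p<\infty$, $p'=p/(p-1)$ and $\bar p=\max\{2,p\}$. The space $\cP_p(\R^2)$ consists of the Borel probability measures with finite $p$-th moment. Its metric is
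\[
W_p(\mu,\nu)=\inf\big(\E|y-y'|^p\big)^{1/p},
\]
where the infimum runs over pairs of random variables $y,y'$ with laws $\mu,\nu$. We write $\langle\varphi,\sigma\rangle=\int\varphi\,d\sigma$.

\begin{definition}
Let $0<\theta\le1$. The $\theta$-snowflake of a metric space $(M,d)$ embeds into $\cP_p(\R^2)$ with distortion $D$ if there is a map $f$ with
\[
D^{-1}d(x,x')^\theta\le W_p(f(x),f(x'))\le d(x,x')^\theta\qquad\text{for all }x,x'\in M.
\]
(A scaling factor can be absorbed by dilating the plane.) We call $\cP_p(\R^2)$ \emph{$\theta$-snowflake universal} if one $D$ works for all finite metric spaces.
\end{definition}

Our test spaces are the grids $\Omega_m=([-1,1]\cap\frac1m\Z)^m$, $m\ge2$, with the metric $\|x-x'\|_\infty$. The notation $A\lesssim B$ means $A\le CB$. In Section \ref{sec:BB} the constant $C$ is absolute. In Sections \ref{sec:mixed} and \ref{sec:proof} it may depend on $p$ and $\theta$.

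\subsection{Main Results}\label{sec:results}

\begin{theorem}\label{thm:main}
Let $1<p<\infty$ and $0<\theta\le1$. Then $\cP_p(\R^2)$ is not $\theta$-snowflake universal. More precisely, let $0<c<\theta^2/(p\bar p)$. For arbitrarily large $n$ there is an $n$-point metric space whose $\theta$-snowflake requires distortion at least $(\log n)^c$ in $\cP_p(\R^2)$.
\end{theorem}

The reason is that every H\"older map on a high-dimensional cube nearly identifies two points on opposite faces.

\begin{theorem}[Collapse]\label{thm:collapse}
Let $f:\Omega_m\to\cP_p(\R^2)$ satisfy $W_p(f(x),f(x'))\le\|x-x'\|_\infty^\theta$. Then there are $x,x'\in\Omega_m$ with $\|x-x'\|_\infty=2$ and
\[
W_p(f(x),f(x'))^p\le C(p,\theta)\,(\log m)^3\,m^{-\theta^2/\bar p}.
\]
\end{theorem}

Planarity enters through the following estimate. Here $\eps$ is uniformly distributed on $\{\pm1\}^m$.

\begin{theorem}[Weighted Bourgain--Brezis type inequality]\label{thm:BB}
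There is an absolute constant $C$ with the following property. Let $m\ge2$, let $\sigma_1,\dots,\sigma_m$ be signed measures on $\R^2$, and let $G_\eps\in L^1(\R^2;\R^2)$, all with compact support, satisfy
\[
\Div G_\eps=\sum_{j=1}^m\eps_j\sigma_j\qquad\text{for every }\eps\in\{\pm1\}^m.
\]
Let $\varphi_1,\dots,\varphi_m$ be Lipschitz and let $\omega$ be continuous with $(\sum_j|\nabla\varphi_j|^2)^{1/2}\le\omega$ a.e. Then
\[
\sum_{j=1}^m\langle\varphi_j,\sigma_j\rangle\le C(\log m)^{3/2}\,\E_\eps\int_{\R^2}\omega\,|G_\eps|\,dy.
\]
\end{theorem}

\begin{remark}
The proofs of Theorems \ref{thm:main} and \ref{thm:collapse} also work for $p=1$, with $1$-Lipschitz Kantorovich potentials in place of Lemma \ref{lem:potential}. Only constant weights occur in that case, whereas for $p>1$ it is essential that $C$ does not depend on $\omega$. We do not claim that our exponents are optimal, and we do not decide whether $\cP_p(\R^2)$ is coarsely universal.
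\end{remark}

\section{A Weighted Inequality in Two Dimensions}\label{sec:BB}

We first treat an energy of diagonal form on a torus and prove a primal result for it. A change of variables and dualization then give Theorem \ref{thm:BB}.

\subsection{An Extension Operator on the Torus}

Let $K\in\mathbb N$, $a\in\R$, $a'>0$ and $\Pi=\R^2/(\Z(2^K,a)+\Z(0,a'))$, with coordinates $(x,s)$. Let $\kappa>0$ be smooth on $\Pi$. For $F$ with values in a finite-dimensional normed space $X$ set
\[
\cE_X(F)=\int_\Pi\|\partial_xF\|^2+\kappa\|\partial_sF\|^2\,dx\,ds.
\]
For $X=\R$ we write $\cE$ for this form and for its polarization, and $\cE_I$ for the restriction to the strip $x\in I$.

The lines $x=z$ are circles, and we set $F_z=F(z,\cdot)$. A prime on a function denotes $\partial_s$. A single integral without a domain is taken in $s$ over the circle, and $\|\cdot\|_2$ is the corresponding $L^2$-norm. Sums over nodes or intervals run over one period in $x$.

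The elliptic operator $\partial_x^2+\kappa\partial_s^2$ on the compact manifold $\Pi$ has a smooth invariant density $h>0$. With $q=\kappa h$ this means
\begin{equation}\label{eq:ground}
\partial_x^2h+\partial_s^2q=0.
\end{equation}
For $z\in\R$ and $\ell>0$ define
\[
\Lambda_{z,\ell}(x)=(1-|x-z|/\ell)_+,\qquad Q_{z,\ell}(s)=\int_\R\Lambda_{z,\ell}(x)q(x,s)\,dx.
\]
Write $Q=Q_{z,\ell}$, $\tau=\ell/2$ and $h_\pm=h_{z\pm\ell}$. Testing \eqref{eq:ground} with $\Lambda_{z,\ell}$ gives
\begin{equation}\label{eq:hQ}
h_z-\tau Q''=\bar h:=\tfrac12(h_-+h_+).
\end{equation}
Multiply by $Qb^2$, where $b=b(s)$ is smooth, and integrate by parts. This shows that the two expressions in
\begin{equation}\label{eq:N}
\cN_{z,\ell}(b):=\int Qh_zb^2+\tau\int((Qb)')^2=\int Q\bar hb^2+\tau\int Q^2b'^2
\end{equation}
agree. We also note that
\begin{equation}\label{eq:Nmono}
Q_{z,2\ell}=Q_{z,\ell}+\tfrac12(Q_{z-\ell,\ell}+Q_{z+\ell,\ell}),\qquad \cN_{z,\ell}(b)\lesssim\cN_{z,2\ell}(b).
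\end{equation}
Indeed, the second expression for $\cN_{z\pm\ell,\ell}(b)$ is controlled by the two expressions for $\cN_{z,2\ell}(b)$. This bounds $\tau\int((Q_{z\pm\ell,\ell}b)')^2$, and hence the first expression for $\cN_{z,\ell}(b)$.

We need a one-dimensional energy estimate which holds in every normed space.

\begin{lemma}\label{lem:1D}
Let $\rho,\gamma>0$ be smooth on the circle, let $\beta$ be continuous with values in $X$, and let $B$ solve $\rho B-(\gamma B')'=\rho\beta$. Then $\beta\mapsto B$ has a positive scalar kernel, and
\[
\int\rho\|B\|^2\le\int\rho\|\beta\|^2,\qquad\int\gamma\|B'\|^2\le2\int\rho\|\beta\|^2.
\]
\end{lemma}

\begin{proof}
Lift the equation to $\R$. Its Green function is positive, symmetric and exponentially decaying. Hence $\rho(t)B(t)=\int_\R k(t,u)\beta(u)\,du$ with $k>0$ symmetric and $\int_\R k(t,u)\,du=\rho(t)$. The first estimate is Jensen's inequality.

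For compactly supported $\beta$, integrate $(\gamma B')'=\rho(B-\beta)$ over $(-\infty,s)$. The part $t,u<s$ cancels by symmetry, so
\[
\gamma(s)B'(s)=\iint_{t<s<u}k(t,u)\,(\beta(u)-\beta(t))\,dt\,du.
\]
By dominated convergence this holds whenever $\beta$ has at most linear growth. Let $\pi$ be a primitive of $1/\gamma$. For $\beta=\pi$ we have $B=\pi$, and the left-hand side is $1$. For periodic $\beta$ the Cauchy--Schwarz inequality therefore gives
\[
\|\gamma B'(s)\|^2\le\iint_{t<s<u}k(t,u)\frac{\|\beta(u)-\beta(t)\|^2}{\pi(u)-\pi(t)}\,dt\,du.
\]
Integration against $ds/\gamma$ over one period cancels the denominator. What remains is at most $2\int\rho\|\beta\|^2$.
\end{proof}

Let $R_{z,\ell}\alpha$ be the solution $\Theta$ of $\Theta-\tau(Q\Theta'/h_z)'=\alpha$. By Lemma \ref{lem:1D},
\begin{equation}\label{eq:R}
\|\Theta\|_2^2+\tau\int Q\|\Theta'\|^2/h_z\le3\|\alpha\|_2^2.
\end{equation}
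The next lemma shows that this smoothing of traces is stable in energy.

\begin{lemma}[Traces]\label{lem:trace}
Let $v$ be smooth and real-valued, $\Theta=R_{z,\ell}v_z$, and $b=\Theta'/h_z$. Then
\[
\tau^{-1}\|\Theta-v_z\|_2^2\le\cN_{z,\ell}(b)\lesssim\cE_{(z-\ell,z+\ell)}(v).
\]
\end{lemma}

\begin{proof}
Write $\cN=\cN_{z,\ell}(b)$. The first inequality follows from $\Theta-v_z=\tau(Qb)'$. Differentiating this equation and testing with $Qb$ gives $\cN=\int Qb\,v_z'$. Let $I=(z,z+\ell)$ and $\Lambda=\Lambda_{z,\ell}$. By symmetry it suffices to show
\begin{equation}\label{eq:traceclaim}
\Big|\iint\Lambda qb\,v_z'\Big|\lesssim\cN^{1/2}\cE_I(v)^{1/2},
\end{equation}
where double integrals are over the strip $x\in I$.

Let $\Gamma$ solve $-\partial_x^2\Gamma=q$ and vanish for $x\in\partial I$, and put $\eta=\partial_s\Gamma$. The Green function of $I$ at $(x,x')$ is at most $\ell\Lambda(x')$, so $0\le\Gamma\le\ell Q$. By \eqref{eq:ground}, $\partial_s\eta=h-h^{\rm aff}$, where $h^{\rm aff}\le h_z+h_+$ interpolates $h$ affinely in $x$ on $I$. For each $x$,
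\[
\int b^2\eta^2=-\int b^2\Gamma\,\partial_s\eta-2\int bb'\Gamma\eta\le\int b^2\Gamma h^{\rm aff}+\frac12\int b^2\eta^2+2\int b'^2\Gamma^2.
\]
Thus $\int b^2\eta^2\lesssim\ell\cN$ by \eqref{eq:N}.

Next, integrate $\Lambda^2b^2q\,\partial_s\eta$ by parts, first in $s$ and then in $x$, using $\partial_sq=-\partial_x^2\eta$. We obtain
\[
\iint b^2\big(\Lambda^2qh+(\partial_x(\Lambda\eta))^2\big)=\iint\Lambda^2b^2qh^{\rm aff}+\frac1{\ell^2}\iint b^2\eta^2-2\iint\Lambda^2bb'q\eta.
\]
The first two terms on the right are $\lesssim\cN$. Since $\sup_x|\Lambda\eta|^2\le\ell\int_I(\partial_x(\Lambda\eta))^2dx$, the last one is at most $\frac12\iint b^2(\partial_x(\Lambda\eta))^2+2\ell\int Q^2b'^2$. Hence the left-hand side is $\lesssim\cN$.

Finally, both $\eta$ and $\Lambda(v-v_z)$ vanish for $x\in\partial I$. Integration by parts yields
\[
\iint\Lambda qb\,v_z'=\iint\Lambda qb\,\partial_sv+\iint b\big(\partial_x(\Lambda\eta)-2\eta\,\partial_x\Lambda\big)\partial_xv+\iint\Lambda qb'(v-v_z).
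\]
Now \eqref{eq:traceclaim} follows from the Cauchy--Schwarz inequality. In the first term we use $q^2=qh\kappa$, and in the last $\sup_x|v-v_z|^2\le\ell\int_I(\partial_xv)^2dx$.
\end{proof}

We now define the extension. For an interval $I=(z-\ell,z+\ell)$ we write $\Lambda_I,Q_I,\tau_I,R_I$ for the objects above. The subscripts $\pm$ refer to its endpoints. Given smooth traces $\Theta_\pm$, set
\[
\Theta_z=R_I\big(\tfrac12(\Theta_-+\Theta_+)\big),
\]
and repeat this on both halves of $I$, and so on. At each dyadic point $z$ we call $B_z=\Theta_z'/h_z$ the \emph{slope}. Put $\Delta_I\Theta=\Theta_z-\frac12(\Theta_-+\Theta_+)$. By definition $\Delta_I\Theta=\tau(QB_z)'$. Differentiating and using \eqref{eq:hQ}, we find
\begin{equation}\label{eq:slope}
\tfrac12\sum_\pm Qh_\pm(B_z-B_\pm)=\tau(Q^2B_z')'.
\end{equation}
This is the equation of Lemma \ref{lem:1D} with $\rho=Q\bar h$, $\gamma=\tau Q^2$ and $\beta=\sum_\pm h_\pm B_\pm/(2\bar h)$.

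Let $\lambda_\pm$ be the barycentric coordinates on $I$, and set
\[
Q_I^\pm=\int_I\lambda_\pm q\,dx,\qquad V_I(B)=\sum_\pm\int Q_I^\pm h_\pm\|B_\pm\|^2.
\]
For the two halves $I_\pm$ of $I$ we have $Q_I^\pm=Q_{I_\pm}^\pm+Q/2$, and therefore
\begin{equation}\label{eq:V}
V_{I_-}(B)+V_{I_+}(B)-V_I(B)=\int Qh_z\|B_z\|^2-\frac12\sum_\pm\int Qh_\pm\|B_\pm\|^2.
\end{equation}
Let $\Theta^{(n)}$ interpolate $\Theta$ affinely in $x$ on the dyadic intervals $J\subseteq I$ of generation $n$, and define $h^{(n)}$ likewise. By convexity and the uniform continuity of $\log h$,
\begin{equation}\label{eq:vertical}
\iint_{x\in I}\kappa\|\partial_s\Theta^{(n)}-h^{(n)}b\|^2\le(1+o(1))\sum_{J\text{ of generation }n}V_J(B-b)
\end{equation}
as $n\to\infty$, for every $b=b(s)$. In the scalar case we define the dissipation and the excess by
\begin{align*}
d_I&=\tau\int Q^2B_z'^2+\frac12\sum_\pm\int Qh_\pm(B_z-B_\pm)^2,\\
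E_I&=\inf_b\Big\{V_I(B-b)+|I|\int(Q_I^-+Q_I^+)^2b'^2\Big\}.
\end{align*}

\begin{lemma}\label{lem:energy}
Let $X=\R$. The functions $\Theta^{(n)}$ converge weakly in $H^1$ to a function $\Theta$, called the extension, and
\begin{enumerate}
\item $\cE_I(\Theta)\le|I|^{-1}\|\Theta_+-\Theta_-\|_2^2+V_I(B)$,
\item $\sum_{J\subseteq I}d_J\le E_I$,
\item $|\cE_I(\Theta,\psi)|\le E_I^{1/2}\cE_I(\psi)^{1/2}$ for Lipschitz $\psi$ vanishing for $x\in\partial I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $b$ and let $e=B-b$. Test \eqref{eq:slope} with $2e_z$. We use
\[
2e_z(B_z-B_\pm)=e_z^2-e_\pm^2+(B_z-B_\pm)^2,\qquad 2B_z'e_z'=e_z'^2+B_z'^2-b'^2,
\]
and \eqref{eq:N} for $e_z$. The result is
\begin{equation}\label{eq:identity}
\int Qh_ze_z^2+\tau\int((Qe_z)')^2+d_I=\frac12\sum_\pm\int Qh_\pm e_\pm^2+\tau\int Q^2b'^2.
\end{equation}
Write $e_J$ for the value of $e$ at the midpoint of $J$. Summation with the help of \eqref{eq:V} gives
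\begin{equation}\label{eq:telescope}
\sum_{\text{gen. }n}V_J(e)+\sum_{\text{gen. }<n}\Big(\tau_J\int((Q_Je_J)')^2+d_J\Big)\le V_I(e)+|I|\int(Q_I^-+Q_I^+)^2b'^2.
\end{equation}
This proves 2. The functions $\partial_x\Lambda_J$ are orthogonal, with squared norm $1/\tau_J$. So the convergence and 1.\ follow from \eqref{eq:vertical} and \eqref{eq:telescope} with $b=0$.

For 3., expand $\psi=\sum_J\Lambda_J\Delta_J\psi$. Then
\[
\sum_J\int(Q_Jb)'\Delta_J\psi=\iint\partial_s(qb)\,\psi=-\iint\kappa hb\,\partial_s\psi.
\]
Consequently
\[
\cE_I(\Theta,\psi)=\sum_J\int(Q_Je_J)'\Delta_J\psi+\iint\kappa(\partial_s\Theta-hb)\,\partial_s\psi.
\]
Apply the Cauchy--Schwarz inequality, \eqref{eq:vertical} and \eqref{eq:telescope}, and take the infimum over $b$.
\end{proof}

We want to show that the excess decays geometrically in the generation. The difficulty is that $q$ may concentrate near an endpoint of $I$, where $d_I$ does not see it. The following lemma deals with this.

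\begin{lemma}\label{lem:chain}
Let $\Theta$ be a scalar extension on $J_0=(z,z+L)$, let $J_n=(z,z+2^{-n}L)$ and $M=Q_{z,L}$, and put
\[
A=\int Mh_{z+L}(B_{z+L}-B_z)^2+L\int M^2B_z'^2.
\]
Then $E_{J_n}\lesssim(3/4)^nA$ for $n\ge1$. The same holds to the left of $z$.
\end{lemma}

\begin{proof}
Take $b=B_z$. Let $h_n,e_n$ be the values of $h$ and $B-b$ at $z+2^{-n}L$. Set $a_n=\int Mh_ne_n^2$ and $A_n=2^{-n}A$.

Fix $n\ge0$ and write $Q=Q_{J_n}\le2M$, $\tau=2^{-n-2}L$, $e=e_{n+1}$ and $u=Qe$. Since $B-b$ vanishes at $z$, identity \eqref{eq:identity} on $J_n$ gives
\begin{equation}\label{eq:onestep}
\int Qh_ze^2+\tau\int\big(u'^2+Q^2e'^2+Q'^2e^2\big)\lesssim a_n+A_n.
\end{equation}
Multiplying \eqref{eq:slope} on $J_n$ by $2e/Q$ and using \eqref{eq:hQ}, we obtain the pointwise inequality
\[
h_{n+1}e^2\le\tfrac12h_ne_n^2+\tau(Qe^2)''+2\tau e\,(Qb''+2Q'b').
\]
Integration against $M$ yields
\begin{equation}\label{eq:recursion}
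a_{n+1}\le\frac{a_n}2+\tau\int M''Qe^2+2\tau\int Mb'\Big(2Q'e-u'-\frac{M'}Mu\Big).
\end{equation}
By \eqref{eq:hQ}, $M''\le2h_z/L$. Hence the second term on the right is $\lesssim2^{-n}(a_n+A_n)$. Moreover,
\[
\int\Big(\frac{M'}M\Big)^2u^2=\int\frac{M''}Mu^2+2\int\frac{M'}Muu',
\quad\text{so}\quad
\int\Big(\frac{M'}M\Big)^2u^2\le\frac8L\int Qh_ze^2+4\int u'^2.
\]
By \eqref{eq:onestep}, the last term in \eqref{eq:recursion} is therefore $\lesssim A_n^{1/2}(a_n+A_n)^{1/2}$. Altogether
\[
a_{n+1}\le(\tfrac58+C2^{-n})a_n+C2^{-n}A,\qquad a_0\le A,
\]
and thus $a_n\lesssim(3/4)^nA$. For $n\ge1$ we have $Q_{J_n}^-+Q_{J_n}^+\le2M$, so $E_{J_n}\le2a_n+4A_n$.
\end{proof}

\begin{proposition}[Decay of the excess]\label{prop:decay}
There is an absolute constant $\delta\in(0,1/2]$ with the following property. Let $\ell=2^{-k}$ with $k\ge3-K$. Prescribe smooth scalar traces at the nodes $z\in\zeta+\ell\Z$ and extend them between consecutive nodes. Then, with $\cN=\sum_z\cN_{z,2\ell}(B_z)$,
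\[
\bar E_n:=\sum_{J\text{ of generation }n}E_J\lesssim4^{-\delta n}\cN\qquad(n\ge0).
\]
\end{proposition}

\begin{proof}
Let $\bar d_n$ be the sum of $d_J$ over generation $n$, and let $S_n=\sum_{i\ge n}\bar d_i$. By Lemma \ref{lem:energy}, $S_n\le\bar E_n$. Taking $b=0$ gives $\bar E_0\le\cN$.

Let $J$ have generation $n\ge1$, and let $z$ be the endpoint which it shares with its parent. We apply Lemma \ref{lem:chain} at $z$. If $z$ is a node, then $J=J_n$ with $L=\ell$, and by \eqref{eq:Nmono}
\[
A\lesssim\cN_{z,2\ell}(B_z)+\cN_{z\pm\ell,2\ell}(B_{z\pm\ell}).
\]
Otherwise $z$ is the midpoint of an interval $I$ of generation $i\le n-2$. Then $J=J_{n-i-1}$ with $L=|I|/2$, and $A\le2d_I$. Each $z$ serves at most two intervals of generation $n$. Hence
\begin{equation}\label{eq:hole}
S_n\le\bar E_n\lesssim(3/4)^n\cN+\sum_{i<n}(3/4)^{n-i}\bar d_i.
\end{equation}
For $1<\lambda\le5/4$ and every $N$, summation by parts with $\bar d_i=S_i-S_{i+1}$ gives
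\[
\sum_{n\le N}\lambda^nS_n\lesssim\cN+\sum_{i\le N}\lambda^i\bar d_i\le2\cN+(\lambda-1)\sum_{i\le N}\lambda^iS_i.
\]
For $\lambda=4^\delta$ close to $1$ the last term can be absorbed. Then $\sum_i\lambda^i\bar d_i\lesssim\cN$, and \eqref{eq:hole} gives the claim.
\end{proof}

\subsection{The Primal Result}

Let $I=(z-\ell,z+\ell)$ with $\ell=2^{-k}$, $k\ge3-K$. For smooth $\alpha=\alpha(s)$, prescribe the trace $R_{z,2\ell}\alpha$ at $z$ and the trace $0$ at $z\pm\ell$. Extend on both halves of $I$, and by zero outside $I$. We call the result $U_I\alpha=U_{z,\ell}\alpha$. By \eqref{eq:R} and Lemma \ref{lem:energy}, $U_I$ is bounded from $L^2$ to $H^1$. For $f\in H^1(\Pi)$ we define $f^I=f^{z,\ell}\in L^2$ by
\[
\int\alpha f^I=\cE(U_I\alpha,f).
\]
All these operators act componentwise on vector-valued functions.

Let $L^r_N$ be the $L^r$-space of the uniform probability measure on $N$ points. For $r\ge2$ the function $\Phi=\|\cdot\|^2$ on $L^r_N$ satisfies (see \cite{BCL})
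\begin{equation}\label{eq:smooth}
\Phi(\xi+\eta)\le\Phi(\xi)+\langle\nabla\Phi(\xi),\eta\rangle+(r-1)\Phi(\eta).
\end{equation}
Its gradient $\nabla\Phi:L_N^r\to L^{r'}_N$ is $2(r-1)$-Lipschitz, and $\|\nabla\Phi(\xi)\|=2\|\xi\|$.

The operators $U_I$ obey an upper bound in $L^r_N$ and, simultaneously, a lower bound in Hilbert space.

\begin{theorem}[Primal result]\label{thm:primal}
\begin{enumerate}
\item Let $X=L^r_N$ with $2\le r<\infty$. Let $I$ run through the dyadic intervals of length at most $2^{K-2}$, all shifted by some $\zeta$. If the $\alpha_I$ are smooth and $X$-valued, and only finitely many are nonzero, then
\[
\cE_X\Big(\sum_IU_I\alpha_I\Big)\lesssim r^3\sum_I|I|^{-1}\|\alpha_I\|_2^2.
\]
\item Let $f$ be smooth and real-valued. Assume that its spectrum with respect to the operator $\mathcal L=-\partial_x^2-\partial_s\kappa\partial_s$ on $L^2(\Pi)$ lies in $[4^{3-K},\infty)$. Then
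\[
\cE(f)\lesssim\sum_{k\ge3-K}\int_0^{2^K}\|f^{z,2^{-k}}\|_2^2\,dz.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For 1., let $F=\sum_IU_I\alpha_I$ and $\mathcal A=\sum_I|I|^{-1}\|\alpha_I\|_2^2$. At the midpoint $z$ of a dyadic interval $I$ we have
\[
F_z=R_I\big(\tfrac12(F_-+F_+)\big)+\vartheta_I,\qquad\vartheta_I=R_{z,|I|}\alpha_I.
\]
Accordingly the slope of $F$ is $B_z=B^0_I+\vartheta_I'/h_z$, where $B_I^0$ solves \eqref{eq:slope} and comes from the strict ancestors of $I$.

\medskip\noindent\textbf{Step 1.} \emph{$\mathcal R:=\sum_I\tau_I\int Q_I^2\|(B_I^0)'\|^2\lesssim r^2\mathcal A$.}

Let $B_I^{n}$, $n\ge1$, be the contribution of the $n$-th ancestor of $I$. Consider the linear map
\[
T_n:\big(|J|^{-1/2}\alpha_J\big)_J\longmapsto\big(\tau_I^{1/2}Q_I(B_I^n)'\big)_I
\]
on $\ell^2(L^2(X))$. For $X=L_N^2$ its norm is $\lesssim2^{-\delta n}$. This follows from Lemma \ref{lem:energy} and Proposition \ref{prop:decay}, because $\cN\lesssim|J|^{-1}\|\alpha_J\|_2^2$ for $U_J\alpha_J$ by \eqref{eq:R}.

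For an arbitrary normed space the norm of $T_n$ is $\lesssim1$. To see this, let $\tilde B$ denote the slopes of $U_J\alpha_J$. Lemma \ref{lem:1D} and $Q_I\le2Q_I^\pm$ give $\tau_I\int Q_I^2\|(B_I^n)'\|^2\le2V_I(\tilde B)$. By positivity, $\|\tilde B\|$ is dominated by the scalar solution of the recursion \eqref{eq:slope} whose initial data are the norms of those of $\tilde B$. The derivation of \eqref{eq:telescope} uses only this recursion. With $b=0$ and \eqref{eq:R}, it bounds the sum of $V_I(\tilde B)$ over one generation by $C|J|^{-1}\|\alpha_J\|_2^2$.

Complex interpolation between $L^2_N$ and $L^\infty_N$ gives $\|T_n\|\lesssim2^{-2\delta n/r}$ for $X=L^r_N$. Summing over $n$ proves the claim.

\medskip\noindent\textbf{Step 2.} \emph{Proof of 1.}

Fix $I$ and drop the index. By \eqref{eq:hQ},
\[
\int Qh_z\Phi(B^0)=\int Q\bar h\,\Phi(B^0)-\tau\int Q'^2\Phi(B^0)-\tau\int QQ'(\Phi(B^0))'.
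\]
Apply Lemma \ref{lem:1D} to the first term and Young's inequality to the last. This gives
\[
\int Qh_z\|B^0\|^2+\frac\tau2\int Q'^2\|B^0\|^2\le\frac12\sum_\pm\int Qh_\pm\|B_\pm\|^2+2\tau\int Q^2\|(B^0)'\|^2.
\]
By \eqref{eq:smooth}, an integration by parts, and \eqref{eq:R},
\begin{align*}
\int Qh_z\big(\|B_z\|^2-\|B^0\|^2\big)&\le-\int\big\langle(Q\nabla\Phi(B^0))',\vartheta\big\rangle+r\int Q\|\vartheta'\|^2/h_z\\
&\le\frac\tau4\int Q'^2\|B^0\|^2+\tau\int Q^2\|(B^0)'\|^2+\frac{Cr^2}{|I|}\|\alpha_I\|_2^2.
\end{align*}
Add these inequalities and sum over $I$ using \eqref{eq:V}. Since $V_I(B)=0$ for the largest intervals, Step 1 yields
\[
\sup_n\sum_{|J|=2^{-n}}V_J(B)+\sum_I\tau_I\int Q_I'^2\|B_I^0\|^2\lesssim\mathcal R+r^2\mathcal A\lesssim r^2\mathcal A.
\]
By \eqref{eq:vertical} this bounds the part of $\cE_X(F)$ which contains $\partial_sF$. As $\Delta_IF=\tau_I(Q_IB_I^0)'+\vartheta_I$, it also gives $\sum_I\tau_I^{-1}\|\Delta_IF\|_2^2\lesssim r^2\mathcal A$. For fixed $s$, the series $\partial_xF=\sum_I\partial_x\Lambda_I\,\Delta_IF$ is a dyadic martingale. Applying \eqref{eq:smooth} to one generation after the other, we get
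\[
\int_\Pi\|\partial_xF\|^2\le r\sum_I\tau_I^{-1}\|\Delta_IF\|_2^2\lesssim r^3\mathcal A.
\]

\medskip\noindent\textbf{Step 3.} \emph{An approximation of the identity.}

Let $\zeta$ be uniform in $[0,2^K)$ and $\ell=2^{-k}$. For smooth $v$ put $P_kv=\sum_{z\in\zeta+\ell\Z}U_{z,\ell}v_z$. This is the extension of the traces $\Theta_z=R_{z,2\ell}v_z$. By Lemma \ref{lem:trace},
\[
\cN+\ell^{-1}\sum_z\|\Theta_z-v_z\|_2^2\lesssim\cE(v).
\]
Lemma \ref{lem:energy}, the Poincar\'e inequality in $x$, and Proposition \ref{prop:decay} now give
\begin{equation}\label{eq:Pk}
\cE(P_kv)\lesssim\cE(v),\qquad\|P_kv-v\|_{L^2(\Pi)}^2\lesssim4^{-k}\cE(v),\qquad\bar E_n\lesssim4^{-\delta n}\cE(v).
\end{equation}
Let $f_j=\mathbf 1_{[4^j,4^{j+1})}(\mathcal L)f$. For an integer $k_0$, to be chosen below, set $v_k=\sum_{k-k_0\le j<k}f_j$. We claim that
\begin{equation}\label{eq:almost}
\E_\zeta|\cE(P_kv_k-v_k,f_j)|\lesssim2^{-\delta|j-k|/2}\,\cE(v_k)^{1/2}\cE(f_j)^{1/2}.
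\end{equation}
For $j<k$ this follows from \eqref{eq:Pk} and $\|\mathcal Lf_j\|_{L^2(\Pi)}\le2^{j+1}\cE(f_j)^{1/2}$.

For $j\ge k$ we have $\cE(v_k,f_j)=0$. Let $n=\lfloor(j-k)/2\rfloor$ and
\[
\chi(x)=\min\{1,2^j\operatorname{dist}(x,\zeta+2^{-k-n}\Z)\}.
\]
For fixed $x$, the probability that $\chi(x)<1$ is at most $2^{k+n-j+1}$. Since $4^j\|f_j\|^2_{L^2(\Pi)}\le\cE(f_j)$, we find
\[
\cE(\chi f_j)\lesssim\cE(f_j),\qquad\E_\zeta\,\cE((1-\chi)f_j)\lesssim2^{k+n-j}\cE(f_j).
\]
Estimate $\cE(P_kv_k,\chi f_j)$ by part 3 of Lemma \ref{lem:energy} on the intervals of generation $n$, and estimate $\cE(P_kv_k,(1-\chi)f_j)$ by the Cauchy--Schwarz inequality. With \eqref{eq:Pk} this proves \eqref{eq:almost}.

\medskip\noindent\textbf{Step 4.} \emph{Proof of 2.}

We have $\sum_k\cE(v_k,f)=\sum_k\cE(v_k)=k_0\cE(f)$. Hence \eqref{eq:almost} implies
\[
\sum_k\E_\zeta\,\cE(P_kv_k,f)\ge(k_0-C\sqrt{k_0})\,\cE(f)\ge\cE(f)
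\]
if $k_0$ is a large absolute constant. On the other hand,
\[
\E_\zeta\,\cE(P_kv_k,f)=2^k\int_0^{2^K}\!\!\int(v_k)_z\,f^{z,2^{-k}}\,dz\le2^{k_0}\cE(v_k)^{1/2}\Big(\int_0^{2^K}\|f^{z,2^{-k}}\|_2^2\,dz\Big)^{1/2}.
\]
The Cauchy--Schwarz inequality in $k$ completes the proof.
\end{proof}

\subsection{Arbitrary Weights}

\begin{proposition}[Dual result]\label{prop:dual}
Let $w>0$ be smooth on $\mathbb T^2=\R^2/\Z^2$, let $2\le r<\infty$ and $Y=L_N^{r'}$. Let $T:\R^m\to Y$ be linear with $\|T\xi\|\ge|\xi|$. Suppose that $f:\mathbb T^2\to\R^m$ and the $Y$-valued vector field $G$ are smooth and that $\Div G=-\Div(w\nabla Tf)$. Then
\[
\int_{\mathbb T^2}w|\nabla f|^2\,dy\lesssim r^3\int_{\mathbb T^2}\big\||G|\big\|_Y^2\,\frac{dy}w.
\]
\end{proposition}

\begin{proof}
Let $u$ solve $\Div(w\nabla u)=0$ with $u(y)-y_1$ periodic, and let $\nabla v=w(-\partial_2u,\partial_1u)$. By the Hartman--Wintner theorem \cite{HaWi}, the zeros of $\nabla u$ are isolated and have negative index. The indices of a vector field on a torus add up to zero, so there are no zeros (compare \cite{AlNe}).

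Thus $(x,s)=(u,v)$ has Jacobian $w|\nabla u|^2>0$. Its periods are of the form $(1,a)$ and $(0,a')$, with $a'=\int_{\mathbb T^2}w|\nabla u|^2>0$. The induced map of tori is a covering which is bijective on fundamental groups, hence a diffeomorphism. In the new coordinates $\int w|\nabla F|^2dy=\cE(F)$ with $\kappa=w^2$.

The left-hand side of the claim does not change if we subtract from $f$ its mean with respect to $dx\,ds$. The $\mathcal L$-spectrum of its components $f_{(i)}$ is then bounded away from zero. Pass to the $2^K$-fold cover $\Pi$ in the $x$-direction. This multiplies both sides of the claim by $2^K$ and does not change the spectrum of the $f_{(i)}$. For large $K$, part 2 of Theorem \ref{thm:primal} applies to them.

Let $\mathcal G=\int\||G|\|_Y^2\,dy/w$, taken over the cover. For $F$ with values in $X=L^r_N$, the equation for $G$ and the identity $\nabla F=\partial_xF\,\nabla u+\partial_sF\,\nabla v$ give
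\[
\Big|\int w\langle\nabla F,\nabla Tf\rangle\,dy\Big|=\Big|\int\langle\nabla F,G\rangle\,dy\Big|\lesssim\cE_X(F)^{1/2}\mathcal G^{1/2}.
\]
Insert $F=\sum_IU_I\alpha_I$. By part 1 of Theorem \ref{thm:primal} and duality, for every shift $\zeta$,
\[
\sum_I|I|\sum_{i=1}^m\|f_{(i)}^I\|_2^2\le\sum_I|I|\int\|T(f^I)\|_Y^2\lesssim r^3\mathcal G.
\]
The average of the left-hand side over $\zeta$ equals $\sum_i\sum_k\int_0^{2^K}\|f_{(i)}^{z,2^{-k}}\|_2^2\,dz$. By part 2 of Theorem \ref{thm:primal} it controls $\sum_i\cE(f_{(i)})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BB}]
There is a $4$-wise independent family $\eps^1,\dots,\eps^N\in\{\pm1\}^m$ with $N\le16m^4$. For example, take a field of characteristic two whose size lies in $[m,2m)$, evaluate all polynomials of degree at most three at $m$ distinct points, and apply a nontrivial additive character. Multiplication by a fixed sign vector preserves $4$-wise independence. By averaging over this vector we may assume that
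\[
\int\omega\bar G\le\E_\eps\int\omega|G_\eps|,\qquad\text{where }\bar G=\frac1N\sum_{n=1}^N|G_{\eps^n}|.
\]
Let $r=\max\{2,\log N\}$ and $Y=L_N^{r'}$, so that $\|\cdot\|_{L^1_N}\le\|\cdot\|_Y\le e\|\cdot\|_{L^1_N}$. Comparing second and fourth moments shows that $T\xi=\sqrt3\,(\xi\cdot\eps^n)_n$ satisfies $\|T\xi\|_Y\ge|\xi|$. The field $G=\sqrt3\,(G_{\eps^n})_n$ satisfies $\Div G=T\sigma$ and $\||G|\|_Y\lesssim\bar G$.

After mollification and scaling, $\sigma$ and $G$ are smooth and supported in the open unit square. Cutting off the $\varphi_j$ and changing $\omega$ away from these supports, we regard everything as defined on $\mathbb T^2$. We may assume $\omega>0$. For $\eta>0$ choose a smooth $w$ with $\bar G/\omega+\eta\le w\le\bar G/\omega+2\eta$. The $\sigma_j$ have mean zero, so we can solve $-\Div(w\nabla f)=\sigma$. By Proposition \ref{prop:dual},
\[
\sum_j\langle\varphi_j,\sigma_j\rangle\le\Big(\int w\omega^2\Big)^{1/2}\Big(\int w|\nabla f|^2\Big)^{1/2}\lesssim r^{3/2}\Big(\int\omega\bar G+2\eta\int\omega^2\Big)^{1/2}\Big(\int\omega\bar G\Big)^{1/2},
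\]
with all integrals over $\mathbb T^2$. Let $\eta\to0$.
\end{proof}

\section{Potentials and Transport Fields with Mixed Bounds}\label{sec:mixed}

We first construct a linear functional which detects $W_p$ and whose gradient is controlled in the whole plane.

\begin{lemma}\label{lem:potential}
Let $\mu,\nu\in\cP_p(\R^2)$ be finitely supported. There are a Lipschitz function $\varphi$ and a $1$-Lipschitz function $\ell\ge0$ such that
\[
\langle\varphi,\nu-\mu\rangle\ge W_p(\mu,\nu)^p,\qquad|\nabla\varphi|\lesssim\ell^{p-1}\ \text{a.e.},\qquad\|\ell\|_{L^p(\mu)}\lesssim W_p(\mu,\nu).
\]
\end{lemma}

\begin{proof}
We may assume $W=W_p(\mu,\nu)>0$. For a bounded Lipschitz function $u_0$ consider the Hopf--Lax semigroup
\[
u_t(y')=\inf_y\big(u_0(y)+t^{1-p}|y-y'|^p\big).
\]
It is Lipschitz in $(y',t)$, nonincreasing in $t$, and solves $\partial_tu+c_p|\nabla u|^{p'}=0$ a.e.\ with $c_p>0$, see \cite[Section 3.3]{Ev}. By Kantorovich duality \cite{Vi} we can choose $u_0$ with $\langle u_1,\nu\rangle-\langle u_0,\mu\rangle\ge W^p/2$.

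The semigroup property gives $\langle u_1,\nu\rangle\le\langle u_{3/4},\mu\rangle+4^{p-1}W^p$. Hence $\langle u_0-u_{3/4},\mu\rangle\le4^{p-1}W^p$. Define
\[
\varphi=8\int_{1/4}^{1/2}u_t\,dt,\qquad\ell(y')=\inf_y\big((u_0(y)-u_{3/4}(y))^{1/p}+|y-y'|\big).
\]
Since $2u_1\le\varphi\le2u_0$ and $\ell^p\le u_0-u_{3/4}$, the first and the third assertion hold. By Jensen's inequality and the equation for $u$, for a.e.\ $y'$ and every $y$,
\[
|\nabla\varphi(y')|^{p'}\lesssim u_{1/4}(y')-u_{1/2}(y')\le u_0(y)-u_{3/4}(y)+2\cdot4^{p-1}|y-y'|^p.
\]
This is the second assertion.
\end{proof}

Now fix a finitely supported $\lambda\in\cP_p(\R^2)$ and positive $1$-Lipschitz functions $\ell_1,\dots,\ell_m$ with $\|\ell_j\|_{L^p(\lambda)}\lesssim1$. Set
\[
\omega=\Big(\sum_j\ell_j^{2(p-1)}\Big)^{1/2},\qquad\ell=\max_j\ell_j.
\]
Let $\mathcal K\mu$ be the law of $y+m^{-3}\ell(y)\xi$, where $y$ has law $\mu$ and $\xi$ is independent and uniform in the unit disc. We extend $\mathcal K$ linearly to signed measures.

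The next result splits a transport field into two parts. One is dominated by a fixed function. The other may concentrate, but its integral bound is only of order $\sqrt m$, whatever the value of $p$.

\begin{proposition}\label{prop:split}
There is $H\ge0$ with $\int\omega H\lesssim m^8$ such that the following holds. For all finitely supported $\mu,\nu$ within $W_p$-distance $4$ of $\lambda$ there are compactly supported fields $g^1,g^2\in L^1(\R^2;\R^2)$ with
\begin{enumerate}
\item $\Div(g^1+g^2)=\mathcal K(\mu-\nu)$,
\item $|g^1|\le H$ and $\int\omega|g^1|\lesssim m^{1-1/\bar p}\,W_p(\mu,\nu)$,
\item $\int\omega|g^2|\lesssim m^{1/2}\,W_p(\mu,\nu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Gluing two optimal couplings, we find random variables $y_*,y_0,y_1$ with laws $\lambda,\mu,\nu$ such that $\|y_0-y_1\|_p=W_p(\mu,\nu)$ and such that $\varrho=\max_i|y_i-y_*|$ satisfies $\|\varrho\|_p\lesssim1$. Let $t$ be uniform in $[0,1]$, with $t$ and $\xi$ independent of each other and of these variables. Put
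\[
y_t=(1-t)y_0+ty_1,\qquad z_t=y_t+m^{-3}\ell(y_t)\xi,\qquad\ell_*=\ell(y_*).
\]
Then $|\dot z_t|\le2|y_0-y_1|$. Define
\[
g^1=\E\big[\mathbf 1_{\{\varrho\le\ell_*/2\}}\,\dot z_t\,\delta_{z_t}\big],\qquad g^2=\E\big[\mathbf 1_{\{\varrho>\ell_*/2\}}\,\dot z_t\,\delta_{z_t}\big].
\]
Assertion 1.\ is the fundamental theorem of calculus along $t\mapsto z_t$. Given all variables except $\xi$, the point $z_t$ is uniform in a disc of radius $m^{-3}\ell(y_t)$. So $g^1$ and $g^2$ are integrable functions with compact support.

If $\varrho\le\ell_*/2$, then $\ell(y_t)\ge\ell_*/2$, $|y_0-y_1|\le\ell_*$ and $|z_t-y_*|\le\ell_*$. Therefore
\[
|g^1|\le H:=3m^6\int\ell(y)^{-1}\mathbf 1_{B(y,\ell(y))}\,d\lambda(y).
\]
As $\omega\le\sqrt m\,\ell^{p-1}$, we get $\int\omega H\lesssim m^{13/2}\int\ell^p\,d\lambda\lesssim m^8$.

Next, $\|\ell_j(z_t)\|_p\le\|\ell_j(y_t)\|_p+m^{-3}\|\ell(y_t)\|_p\lesssim1$. If $p'\ge2$, Minkowski's inequality gives $\|\omega(z_t)\|_{p'}\lesssim m^{1/2}$. If $p'\le2$, then $\omega^{p'}\le\sum_j\ell_j^p$, so $\|\omega(z_t)\|_{p'}\lesssim m^{1/p'}$. H\"older's inequality completes the proof of 2.

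If $\varrho>\ell_*/2$, then $\ell(z_t)\lesssim\varrho$ and hence $\omega(z_t)\lesssim\sqrt m\,\varrho^{p-1}$. H\"older's inequality gives 3.
\end{proof}

\section{Proof of the Non-Embedding Result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:collapse}]
By approximation we may assume that all $f(x)$ are finitely supported, at the price of the H\"older constant $2$. Extend $f$ to $\R^m$ by rounding each coordinate to the nearest point of $[-1,1]\cap\frac1m\Z$. Then $f$ takes finitely many values, all within distance $4$ of $\lambda=f(0)$, and
\begin{equation}\label{eq:holder}
W_p(f(x),f(x'))\le2\big(\|x-x'\|_\infty+1/m\big)^\theta.
\end{equation}
Let $Z$ be a standard Gaussian vector in $\R^m$, and set
\[
s=m^{-\theta/\bar p}\ge m^{-1/2},\qquad F(x)=\E f(x+sZ).
\]
The average is taken in the vector space of signed measures. The map $F$ is smooth, and
\[
\partial_jF(x)=s^{-1}\E[Z_jf(x+sZ)].
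\]

\medskip\noindent\textbf{Step 1.} \emph{Reduction to the derivatives of $F$.}

For $x\in[-1,1]^m$ let $x^{j,\pm}$ be obtained by replacing $x_j$ with $\pm1$. Apply Lemma \ref{lem:potential} to $\mu=f(x^{j,-})$ and $\nu=f(x^{j,+})$, making one choice for each pair of measures, and add $1$ to $\ell$. We obtain functions $\varphi_j=\varphi_j^x$ and $\ell_j=\ell_j^x\ge1$ which do not depend on $x_j$.

Since $\ell_j$ is $1$-Lipschitz, $\|\ell_j\|_{L^p(\mu)}\lesssim1$ for every value $\mu$ of $f$. Moreover,
\begin{equation}\label{eq:philip}
|\varphi_j(y)-\varphi_j(y')|\lesssim(\ell_j(y)+|y-y'|)^{p-1}|y-y'|.
\end{equation}
By H\"older's inequality, $|\langle\varphi_j,\mu-\nu\rangle|\lesssim W_p(\mu,\nu)$ for any two values of $f$. Together with \eqref{eq:holder} this gives $|\langle\varphi_j,F(x')-f(x')\rangle|\lesssim(s\sqrt{\log m})^\theta$ for all $x'$. Let $x$ be uniform in $[-1,1]^m$. Integrating in $x_j$, we find
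\begin{equation}\label{eq:lower}
\E_xW_p\big(f(x^{j,+}),f(x^{j,-})\big)^p\le2\,\E_x\langle\varphi_j^x,\partial_jF(x)\rangle+C(s\sqrt{\log m})^\theta.
\end{equation}
It therefore suffices to prove, for every fixed $x$, that
\begin{equation}\label{eq:goal}
\frac1m\sum_j\langle\varphi_j,\partial_jF(x)\rangle\lesssim(\log m)^3s^\theta.
\end{equation}

Define $\omega,\ell,\mathcal K,H$ from $\ell_1,\dots,\ell_m$ as in Section \ref{sec:mixed}, and set $\sigma_j=\mathcal K\partial_jF(x)$. By \eqref{eq:philip}, every value $\mu$ of $f$ satisfies $|\langle\varphi_j,\mathcal K\mu-\mu\rangle|\lesssim m^{-3}\int\ell^p\,d\mu\lesssim m^{-2}$. Hence
\begin{equation}\label{eq:Kerror}
|\langle\varphi_j,\sigma_j-\partial_jF(x)\rangle|\lesssim m^{-3/2}.
\end{equation}

\medskip\noindent\textbf{Step 2.} \emph{Construction of the fields $G_\eps$.}

Let $b=\lfloor m^{2/\bar p}\rfloor$. Partition $\{1,\dots,m\}$ into $k\le m/b$ blocks of sizes $b_i\in[b,2b]$. For $\eps\in\{\pm1\}^m$ let $\eps^{(i)}$ be equal to $\eps$ on the $i$-th block and zero elsewhere. Put
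\[
N_i=\frac{Z\cdot\eps^{(i)}}{\sqrt{b_i}},\qquad Z^\perp=Z-\sum_{i=1}^k\frac{N_i\,\eps^{(i)}}{\sqrt{b_i}}.
\]
Then $N=(N_i)$ is a standard Gaussian vector in $\R^k$, independent of $Z^\perp$. We have
\[
Z\cdot\eps=\sum_i\sqrt{b_i}\,N_i,\qquad\|Z-Z^\perp\|_\infty\le\|N\|_\infty/\sqrt b.
\]
Let $\mu=f(x+sZ)$ and $\nu=f(x+sZ^\perp)$. As $s/\sqrt b\ge1/m$, \eqref{eq:holder} gives
\begin{equation}\label{eq:step}
\big(\E\,W_p(\mu,\nu)^2\big)^{1/2}\lesssim\Delta:=\Big(s\sqrt{\frac{\log m}b}\Big)^\theta,\qquad\text{and}\qquad\Delta\gtrsim\frac1m.
\end{equation}
Let $g^1,g^2$ be the fields of Proposition \ref{prop:split}, chosen once for each of the finitely many pairs $(\mu,\nu)$. Define
\[
G_\eps^a=s^{-1}\E_Z[(Z\cdot\eps)\,g^a]\quad(a=1,2),\qquad G_\eps=G^1_\eps+G^2_\eps.
\]
Since $\nu$ is independent of the centered variable $Z\cdot\eps$, we have
\[
\Div G_\eps=s^{-1}\E_Z[(Z\cdot\eps)\,\mathcal K\mu]=\sum_j\eps_j\sigma_j.
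\]

\medskip\noindent\textbf{Step 3.} \emph{Estimate of the two parts.}

Changing the sign of $\eps$ on the $i$-th block changes the sign of $N_i$ and leaves $Z^\perp,g^1,g^2$ unchanged. Let $\E'$ be the average over these $2^k$ sign changes. At every point of the plane,
\begin{equation}\label{eq:blocks}
\E'|G^a_\eps|\le\frac{\sqrt{2b}}s\Big(\sum_i|\E_Z[N_ig^a]|^2\Big)^{1/2}.
\end{equation}

For $a=2$ we bound the square root by $\E_Z[|N|\,|g^2|]$. Proposition \ref{prop:split}, the Cauchy--Schwarz inequality and \eqref{eq:step} give
\[
\E_\eps\int\omega|G^2_\eps|\lesssim s^{-1}\sqrt b\,\sqrt k\,\sqrt m\,\Delta\le\frac{m\Delta}s.
\]

For $a=1$ we use the domination. Let $u$ be a component of $g^1$ at a fixed point, so that $|u|\le H$. For a unit vector $v\in\R^k$, split according to whether $|N\cdot v|\le5\sqrt{\log m}$. This gives
\[
\E_Z[(N\cdot v)u]\le5\sqrt{\log m}\;\E_Z|u|+m^{-12}H.
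\]
The supremum of the left-hand side over $v$ is $|\E_Z[Nu]|$. Inserting this into \eqref{eq:blocks} and using $\sqrt b\le m^{1/\bar p}$, we obtain
\[
\E_\eps\int\omega|G^1_\eps|\lesssim\frac{\sqrt b}s\Big(\sqrt{\log m}\;m^{1-1/\bar p}\Delta+m^{-4}\Big)\lesssim\sqrt{\log m}\;\frac{m\Delta}s.
\]

\medskip\noindent\textbf{Step 4.} \emph{Conclusion.}

By Lemma \ref{lem:potential}, $(\sum_j|\nabla\varphi_j|^2)^{1/2}\lesssim\omega$. Theorem \ref{thm:BB} and $b^{-\theta/2}\lesssim s$ yield
\[
\frac1m\sum_j\langle\varphi_j,\sigma_j\rangle\lesssim(\log m)^2\frac\Delta s\lesssim(\log m)^3s^\theta.
\]
With \eqref{eq:Kerror} this proves \eqref{eq:goal}. Averaging \eqref{eq:lower} over $j$, we find $j$ and $x$ such that
\[
W_p\big(f(x^{j,+}),f(x^{j,-})\big)^p\lesssim(\log m)^3m^{-\theta^2/\bar p}.
\]
The grid points obtained by rounding $x^{j,\pm}$ have distance $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
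Suppose that the $\theta$-snowflake of $\Omega_m$ embeds into $\cP_p(\R^2)$ with distortion $D$. By Theorem \ref{thm:collapse},
\[
D^p\gtrsim m^{\theta^2/\bar p}(\log m)^{-3}.
\]
The grid has $n=(2m+1)^m$ points, so $\log n\lesssim m\log m$. Hence, for every $c<\theta^2/(p\bar p)$, we have $D\ge(\log n)^c$ as soon as $m$ is large enough.
\end{proof}

\end{document}
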